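\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\def \bR {\mathbb{R}}
\def \bH {\mathbb{H}}
\def \ep {\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\AVR}{AVR}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Sp}{Sp}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\title{A nonflat Ricci shrinker on Euclidean space and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a complete nonflat shrinking gradient Ricci soliton on $\bR^8$. It is asymptotically conical and bi-Lipschitz to the Euclidean metric, and its squared distance from the origin is strictly convex. There are two consequences: (1) for every $n\ge8$, the Gaussian soliton is not the only shrinker on $\bR^n$; (2) a singularity model of a closed Ricci flow can be contractible and contain no closed minimal submanifold. The proof is a shooting argument which degenerates to a singular shrinker. We identify this limit by integrating against $e^{-f/\tau}$ with $\tau\ne1$, the method behind recent gap theorems for the asymptotic volume ratio.
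\end{abstract}

\section{Introduction}

A \emph{Ricci shrinker} $(M^n,g,f)$ is a complete Riemannian manifold with a smooth function $f$ such that
\begin{equation}\label{eq shrinker}
\Ric+\nabla^2f=\frac12g.
\end{equation}
Shrinkers generate self-similar Ricci flows and serve as models of singularities. The one that models a regular point is the \emph{Gaussian soliton}, namely, flat $\bR^n$ with $f=|x|^2/4$. It is therefore important to know which properties distinguish the Gaussian soliton from all other shrinkers.

Quantitative criteria are well understood. Yokota \cite{Yo12} showed that a shrinker with entropy close to zero is Gaussian; local criteria can be found in \cite{CZ26}. J.~Wang and Y.~Wang \cite{WW25} obtained a criterion in terms of volume. G.~Wang and Y.~Zhang extended it to metric solitons, the singular shrinkers that arise as noncollapsed limits of Ricci flows. Their result involves the asymptotic volume ratio (AVR).

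\begin{Theorem}[{\cite[Theorem 1.2]{WZ26}}]\label{thm WZ}
For each $n$ there is a $\delta>0$ such that the only $n$-dimensional metric soliton with $\AVR\ge1-\delta$ is the Gaussian soliton.
\end{Theorem}

In this paper we study the qualitative problem:
\begin{center}
\emph{Is every Ricci shrinker diffeomorphic to $\bR^n$ flat?}
\end{center}
The answer is yes for $n\le3$, by the classification of shrinkers (see \cite{CCZ08}). Kotschwar \cite{Kot08} proved that it is yes for rotationally symmetric metrics. Conlon-Deruelle-Sun \cite{CDS24} proved the same for K\"ahler shrinkers on $\mathbb{C}^m$ with bounded Ricci curvature. The analogous problem for embedded self-shrinkers in $\bR^3$ was answered affirmatively by Brendle \cite{Bre16}. Moreover, every nonflat simply connected shrinker known to us has nontrivial homology. This includes the K\"ahler examples of \cite{FIK03,DW11,BCCD24}, the examples of Angenent-Knopf \cite{AK22} on products of a Euclidean space and a sphere, and the recent compact non-K\"ahler example of Buttsworth-Wood \cite{BuW26}. To our knowledge, the problem was open in every dimension $n\ge4$.

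We show that the answer is no.

\begin{Theorem}\label{thm main}
There is a smooth, complete, $\Sp(2)\Sp(1)$-invariant Ricci shrinker $(\bR^8,g,f)$ with positive scalar curvature. It has the following properties.
\begin{enumerate}[(a)]
\item $L^{-2}g_{\mathrm{Euc}}\le g\le L^2g_{\mathrm{Euc}}$ for some constant $L$.
\item The function $d_g^2(0,\cdot)$ is smooth and strictly convex.
\item $g$ is asymptotically conical. The link of its cone is a squashed $7$-sphere.
\item $g$ is irreducible and is not K\"ahler.
\end{enumerate}
\end{Theorem}

Let us describe the proof. The invariant solutions of \eqref{eq shrinker} near the origin depend on two parameters: a squashing rate $\ep$ and the scalar curvature $\sigma$ at the origin. We follow each solution until it leaves a region cut out by three inequalities, and we show by a topological argument that some solution never leaves. The main difficulty is the limit $\ep\to\infty$, in which the solutions converge to a shrinker with a singular point.

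To treat this limit we borrow the key idea of \cite{WW25,WZ26}. There, a soliton identity is integrated against $e^{-f/\tau}$ for $\tau\neq1$, the singular set is shown to contribute no boundary term, and the conclusion is drawn from the sign of $\int Re^{-f/\tau}$. We apply this scheme to the traceless Ricci tensor instead of $\nabla f$. At the special value $\tau=\frac n{n-2}$, it forces a complete singular limit to be the Ricci-flat cone over Jensen's Einstein metric on $S^7$ \cite{Jen73}. An oscillation argument on this cone then determines how the nearby solutions leave the region.

Theorem \ref{thm main} has the following applications.

\begin{Corollary}\label{cor app}
\begin{enumerate}[(a)]
\item For every $n\ge8$, there is a nonflat Ricci shrinker on $\bR^n$ which is bi-Lipschitz to the Euclidean metric and contains no closed minimal submanifold of positive dimension.
\item There is a Ricci flow on a closed $8$-manifold which forms a finite-time singularity modeled on a nonflat shrinker diffeomorphic to $\bR^8$.
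\end{enumerate}
\end{Corollary}

\begin{Remark}
\begin{enumerate}[(1)]
\item The smallness in Theorem \ref{thm WZ} cannot be traded for topology. Our shrinker is diffeomorphic to $\bR^8$ and has positive AVR.
\item For rotationally symmetric, asymptotically flat Ricci flows on $\bR^n$, the absence of minimal hyperspheres prevents singularities \cite{OW07}; see also \cite{DiG21}. The flow generated by our shrinker has curvature decaying at infinity and has no closed minimal submanifold at any time, yet it becomes singular.
\item The equations we use are the cohomogeneity one soliton equations of \cite{DW11,DHW13}. Steady and expanding solitons with this symmetry were studied by Chi \cite{Chi24}. Shrinkers near Ricci-flat cones appear in \cite{AK22}, where the linearized solutions oscillate infinitely often at the vertex. This does not happen on our cone. We use instead that they blow up faster than $r^{-2}$. Thresholds of this kind are known for the semilinear heat equation \cite{Lep90} and the harmonic map flow \cite{BiW15}.
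\item Our examples for $n>8$ are products, and the problem remains open for $4\le n\le7$. Remark \ref{rem eight} explains the role of dimension eight.
\end{enumerate}
\end{Remark}

\section{Preliminaries}

\subsection{Basic equations and the $h$-integral}

Write $\Delta_f=\Delta-\langle\nabla f,\nabla\,\cdot\,\rangle$. After adding a constant to $f$, every connected solution of \eqref{eq shrinker}, complete or not, satisfies
\begin{gather}
R+\Delta f=\frac n2,\qquad \nabla R=2\Ric(\nabla f),\qquad R+|\nabla f|^2=f,\label{eq basic1}\\
\Delta_ff=\frac n2-f,\qquad \Delta_fR=R-2|\Ric|^2.\label{eq basic2}
\end{gather}
We always use this normalization.

The proof of Theorem \ref{thm WZ} rests on the function $h(\tau)=\int(4\pi\tau)^{-n/2}e^{-f/\tau}dg$. Once the integral of $\Div(e^{-f/\tau}\nabla f)$ is known to vanish, $h'(\tau)$ is a positive multiple of $(1-\tau)\int Re^{-f/\tau}dg$. We shall use a companion formula. By \eqref{eq basic1} and the contracted Bianchi identity,
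\begin{equation}\label{eq div}
\Div\Big(e^{-f/\tau}\big(\Ric-\tfrac Rng\big)\Big)
=e^{-f/\tau}\left[\Big(1-\frac2n-\frac1\tau\Big)\Ric(\nabla f)+\frac{R}{n\tau}\nabla f\right].
\end{equation}
For $\tau=\frac n{n-2}$, only the scalar curvature survives on the right. Lemma \ref{lem IBP} below is the radial component of this identity.

\subsection{Invariant metrics on $\bR^8$}

Split the metric of the unit sphere $S^7\subset\bH^2$ as $g_{\mathcal V}+g_{\mathcal H}$, along the vertical and horizontal spaces of the Hopf fibration $S^3\to S^7\to S^4$. We consider
\[
g=dr^2+a(r)^2g_{\mathcal V}+b(r)^2g_{\mathcal H},\qquad f=f(r).
\]
By \cite[9.70, 9.82]{Bes87}, the Ricci eigenvalues of $a^2g_{\mathcal V}+b^2g_{\mathcal H}$, of multiplicities $3$ and $4$, are
\[
\lambda_a=\frac2{a^2}+\frac{4a^2}{b^4},\qquad \lambda_b=\frac{12}{b^2}-\frac{6a^2}{b^4}.
\]
The following notation is fixed throughout:
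\begin{gather*}
p=\frac{a'}a,\qquad q=\frac{b'}b,\qquad H=3p+4q,\qquad Q=3p^2+4q^2,\qquad S=3\lambda_a+4\lambda_b,\\
\xi=H-f',\qquad V=a^3b^4,\qquad \rho=Ve^{-f},\qquad y=q-p,\qquad z=\frac{a^2}{b^2},\qquad w=\frac12\log z.
\end{gather*}
Note that $\rho'=\xi\rho$, $w'=-y$ and $Q=\frac17H^2+\frac{12}7y^2$. On radial functions, $\Delta_fu=u''+\xi u'$.

The mixed components of \eqref{eq shrinker} vanish by symmetry, so \eqref{eq shrinker} is equivalent to
\begin{equation}\label{eq ODE}
p'=-\xi p+\lambda_a-\frac12,\qquad q'=-\xi q+\lambda_b-\frac12,\qquad \xi'=-Q-\frac12.
\end{equation}
Together with $a'=pa$ and $b'=qb$, this is an analytic autonomous system on the phase space
\[
\mathcal P=\{(a,b,p,q,\xi)\}=(0,\infty)^2\times\bR^3.
\]
From $R=4-f''-Hf'$ and \eqref{eq ODE} we get
\begin{equation}\label{eq R}
R=7-S+H^2-Q-2Hf'.
\end{equation}
Thus $f'=H-\xi$, $R$ and $f=R+f'^2$ are analytic functions on $\mathcal P$. The vertical, horizontal and radial eigenvalues of the Ricci tensor of $g$ are
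\begin{equation}\label{eq Ric}
\Ric_a=\frac12-f'p,\qquad \Ric_b=\frac12-f'q,\qquad \Ric_r=-H'-Q=\frac12-f''=R+Hf'-\frac72.
\end{equation}

Subtracting the first two equations of \eqref{eq ODE} gives
\begin{equation}\label{eq y}
(\rho y)'=\rho(\lambda_b-\lambda_a)=\frac{\rho F(z)}{a^2},\qquad F(z):=2(1-z)(5z-1).
\end{equation}
The zeros $z=1$ and $z=\frac15$ of $F$ are the round metric and Jensen's metric. The Ricci-flat cone over the latter is the solution
\begin{equation}\label{eq cone}
a=\frac35r,\qquad b=\frac3{\sqrt5}r,\qquad f=\frac{r^2}4,
\end{equation}
which we call the \emph{Jensen cone}.

\subsection{Solutions near the origin}

Local existence near a singular orbit is proved in general in \cite{Buz11}. We need the dependence on the parameters, so we give a direct argument.

\begin{Lemma}\label{lem local}
For each $(\ep,\sigma)\in\bR^2$, there is a solution of \eqref{eq ODE} for small $r>0$ with the following properties.
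\begin{enumerate}[(a)]
\item Near $r=0$, the functions $a/r$, $b/r$ and $f$ are analytic in $(r^2,\ep,\sigma)$, and
\[
\frac ar,\ \frac br=1+O(r^2),\qquad w=-\ep r^2+O(r^4),\qquad f=\sigma+\frac{4-\sigma}{16}r^2+O(r^4).
\]
The metric $g$ extends smoothly over $0\in\bR^8$, and $R(0)=\sigma$.
\item There are absolute constants $\kappa_0,C>0$ such that, if $\ep\ge0$ and $\sigma\in[0,4]$, then the solution is defined for $(1+\ep)r^2\le\kappa_0$ and satisfies $|w+\ep r^2|\le C(1+\ep)^2r^4$ there.
\item If $\ep=0$, then $w\equiv0$. If $\sigma=4$, then $f\equiv R\equiv4$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $t=r^2$, $v=\frac17\log(V/r^7)$ and $\zeta=r\xi-7$, and let a dot denote $r\frac d{dr}$. Then \eqref{eq ODE} becomes
\begin{align*}
\dot t&=2t,&
\ddot v&=-(6+\zeta)(1+\dot v)+\tfrac17r^2S-\tfrac t2,\\
\dot\zeta&=7+\zeta-7(1+\dot v)^2-\tfrac{12}7\dot w^2-\tfrac t2,&
\ddot w&=-(6+\zeta)\dot w+r^2(\lambda_a-\lambda_b).
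\end{align*}
Here $r^2\lambda_a$ and $r^2\lambda_b$ are analytic functions of $(v,w)$. So this is an analytic autonomous system for $(t,v,\dot v,w,\dot w,\zeta)\in\bR^6$ with an equilibrium at $0$. Its linearization is
\[
\dot t=2t,\qquad \ddot v=-6\dot v-12v-\zeta-\tfrac t2,\qquad \dot\zeta=\zeta-14\dot v-\tfrac t2,\qquad \ddot w=-6\dot w+16w.
\]
The eigenvalues are $2,2,2,-1,-6,-8$. The eigenspace of $2$ is three-dimensional. It has coordinates $(t,v,w)$ and is given by
\[
\dot v=2v,\qquad \dot w=2w,\qquad \zeta=-28v-\tfrac t2.
\]

The unstable manifold is analytic. The flow on it has linear part $2I$, which is nonresonant, so it is analytically linearizable by Poincar\'e's theorem \cite[\S24]{Arn88}. Hence there is an analytic map $\Psi$ from a neighborhood of $0$ in the eigenspace to $\bR^6$, tangent to the inclusion, such that $\Psi(r^2Y)$ is an orbit for each $Y$. The $t$-component of $\Psi$ is analytic and homogeneous of degree one, so it is the coordinate $t$. We define our solution to be
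\[
\Psi\Big(r^2,\,-\frac{\sigma}{336}r^2,\,-\ep r^2\Big).
\]
This gives (b). Since $f'=(7\dot v-\zeta)/r$, we get $f''(0)=\frac12-\frac\sigma8$.

To check smoothness, let $\theta_1,\theta_2,\theta_3$ be the Euclidean duals of the three linear vector fields generating the Hopf action. Then $\sum\theta_i^2=r^4g_{\mathcal V}$, and
\[
g=g_{\mathrm{Euc}}+\frac{b^2-r^2}{r^4}\Big(r^2g_{\mathrm{Euc}}-(r\,dr)^2\Big)+\frac{a^2-b^2}{r^4}\sum\theta_i^2.
\]
Both coefficients are analytic in $r^2$, so $g$ is smooth. Finally, $f(0)=R(0)=4-8f''(0)=\sigma$. This proves (a).

Suppose that $\ep=0$ and $w\not\equiv0$. The leading power $r^k$ of $w$ has $k\ge4$, while the equation for $w$ requires $k^2+6k=16$. This is impossible. Similarly, if $\sigma=4$ and $f\not\equiv4$, the leading power $r^k$ of $f-4$ has $k>0$, while \eqref{eq basic2} requires $k^2+6k=0$.
\end{proof}

\section{A rigidity theorem for singular shrinkers}

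In this section we study the solutions that will arise as limits. They need not be smooth at $r=0$. We call a solution of \eqref{eq ODE} on $(0,T)$, where $T\le\infty$, \emph{controlled} if
\begin{equation}\label{eq controlled}
\begin{gathered}
0\le p\le q,\qquad a\le b,\qquad R\ge0,\qquad f'\ge0,\\
f\le\Big(2+\frac r2\Big)^2,\qquad \xi\le\frac7r+4-\frac r2,\qquad V\le r^7e^{6r}.
\end{gathered}
\end{equation}
These conditions pass to locally uniform limits.

\begin{Lemma}\label{lem bounds}
There are absolute constants $c,C>0$ such that every controlled solution satisfies
\begin{gather}
0\le4y\le H\le\frac7r+6,\qquad \Big|\xi+\frac r2\Big|\le\frac7r+4,\qquad \frac r2-4-\frac7r\le f'\le2+\frac r2,\label{eq bounds1}\\
a\ge c\min\{r,1\},\qquad\text{and}\qquad cr\le a\le b\le Cr\quad\text{for }r\le1.\label{eq bounds2}
\end{gather}
In particular, for $r\in[r_1,r_2]\cap(0,T)$ with $r_1>0$, the solution lies in a compact subset of $\mathcal P$ which depends only on $r_1$ and $r_2$.
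\end{Lemma}

\begin{proof}
We have $f'^2=f-R\le(2+r/2)^2$. The rest of \eqref{eq bounds1} follows from $0\le H=\xi+f'$. Since $a\le b$, formula \eqref{eq R} gives
\[
\frac6{a^2}\le\frac6{a^2}+\frac{48-12z}{b^2}=S\le7+H^2.
\]
This is the lower bound for $a$. The upper bound for $b$ follows from $b^4=V/a^3$.
\end{proof}

\subsection{An integration-by-parts formula}

Let $E=\Ric_r-\frac R8=\frac78R+Hf'-\frac72$ be the radial eigenvalue of the traceless Ricci tensor. For $n=8$, the special value in \eqref{eq div} is $\tau=\frac43$.

\begin{Lemma}\label{lem IBP}
Every controlled solution on $(0,\infty)$ satisfies
\[
\int_0^\infty\Big(\frac3{32}R-\frac{12}7y^2\Big)f'\,V^{8/7}e^{-3f/4}\,dr=0.
\]
\end{Lemma}

\begin{proof}
By \eqref{eq basic1} and \eqref{eq Ric},
\[
E'=\frac74\Ric_rf'-(\Ric_r+Q)f'+H\Big(\frac12-\Ric_r\Big).
\]
Using $\Ric_r-R=Hf'-\frac72$, we obtain
\[
E'+\frac87HE=\frac34\Ric_rf'-\Big(Q-\frac{H^2}7\Big)f'=\frac34Ef'+\Big(\frac3{32}R-\frac{12}7y^2\Big)f'.
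\]
Thus the integrand is the derivative of $V^{8/7}e^{-3f/4}E$. It remains to estimate the boundary terms.

Since $0\le R\le f$, \eqref{eq controlled} and \eqref{eq bounds1} give $|E|\le C(r^{-1}+r^2)$. At the singular point, $V^{8/7}\le Cr^8$, so the boundary term tends to zero. At infinity, \eqref{eq bounds1} gives $f\ge r^2/4-Cr$, while $V\le r^7e^{6r}$. So this boundary term tends to zero as well. The same bounds show that the integral converges absolutely.
\end{proof}

\subsection{Rigidity of the Jensen cone}

For a controlled solution, $z$ is nonincreasing. By \eqref{eq bounds2}, it has a limit $z_0\in(0,1]$ as $r\to0$.

\begin{Proposition}\label{prop rigid}
If a controlled solution on $(0,T)$ has $z_0<1$, then $z\equiv\frac15$. If moreover $T=\infty$, then it is the Jensen cone \eqref{eq cone}.
\end{Proposition}

\begin{proof}
Near $r=0$, Lemma \ref{lem bounds} shows that $a$ is comparable to $r$, that $\rho$ is comparable to $r^7$, and that $y\le C/r$. Hence $\rho y\to0$, and \eqref{eq y} gives
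\begin{equation}\label{eq y int}
\rho(r)y(r)=\int_0^r\frac{\rho F(z)}{a^2}.
\end{equation}
If $\frac15<z_0<1$, then $y\ge c/r$ near $0$ for some $c>0$. This is impossible, because $y=-w'$ and $w$ is bounded near $0$. So $z\le z_0\le\frac15$ and $F(z)\le0$. Since $y\ge0$, \eqref{eq y int} forces $F(z)\equiv0$. Thus $z\equiv\frac15$ and $y\equiv0$.

Now let $T=\infty$. Lemma \ref{lem IBP} reads
\[
\int_0^\infty Rf'\,V^{8/7}e^{-3f/4}\,dr=0.
\]
Both $R$ and $f'$ are nonnegative, and $f'>0$ for large $r$. Hence $R=0$ for large $r$, and $R\equiv0$ by analyticity. By \eqref{eq basic2}, $\Ric\equiv0$.

Then \eqref{eq Ric} gives $f''=f'p=\frac12$, so $a$ is an affine function of $r$. It vanishes at $r=0$. Therefore $p=q=1/r$, $f'=r/2$ and $f=r^2/4$. The first equation of \eqref{eq ODE} now gives $\lambda_a=6/r^2$. Since $\lambda_a=\frac{54}{25}a^{-2}$ when $z=\frac15$, we conclude that $a=\frac35r$.
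\end{proof}

\subsection{An oscillation lemma}

\begin{Lemma}\label{lem osc}
There is no sequence of solutions of \eqref{eq ODE} on intervals $(0,T_i)$, with $T_i\to\infty$ and $y_i>0$, which converges in $\mathcal P$ to the Jensen cone, locally uniformly on $(0,\infty)$.
\end{Lemma}

\begin{proof}
Consider any solution with $y>0$ on $(0,T)$, and put $Y=\rho y$. By \eqref{eq y}, $a^2Y'/\rho=F(z)$. Differentiating this and using $z'=-2zy$, we get
\[
\Big(\frac{a^2}\rho Y'\Big)'+\frac{8z(3-5z)}\rho Y=0.
\]
Since $Y>0$, every $\eta\in C_c^1((0,T))$ satisfies
\[
\int\frac{a^2\eta'^2-8z(3-5z)\eta^2}{\rho}\,dr=\int\frac{a^2Y^2}\rho\Big(\Big(\frac\eta Y\Big)'\Big)^2dr\ge0.
\]

Suppose that a sequence as in the statement exists. On the cone, $a^2=\frac9{25}r^2$, $8z(3-5z)=\frac{16}5$, and $\rho$ is a multiple of $r^7e^{-r^2/4}$. Passing to the limit, we obtain
\begin{equation}\label{eq Hardy}
\int_0^\infty\eta'^2r^{-5}e^{r^2/4}dr\ \ge\ \frac{80}9\int_0^\infty\eta^2r^{-7}e^{r^2/4}dr
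\end{equation}
for all $\eta\in C_c^1((0,\infty))$.

This extends to $\eta=r^4e^{-r^2/4}$. Indeed, cutting off on $[\delta,2\delta]$ causes an error $O(\delta^2)$, and the error from cutting off near infinity decays like a Gaussian. For this $\eta$, the two integrals in \eqref{eq Hardy} are
\[
\int_0^\infty\Big(16r-4r^3+\frac{r^5}4\Big)e^{-r^2/4}dr=16
\qquad\text{and}\qquad
\int_0^\infty re^{-r^2/4}dr=2.
\]
So \eqref{eq Hardy} says that $8\ge\frac{80}9$, which is false.
\end{proof}

\begin{Remark}\label{rem eight}
For the fibration $S^{4m+3}\to\bH\mathrm P^m$, the same computation replaces $8$ by $8m$, and $\frac{80}9$ by
\[
\frac{8(m+1)(2m+1)(2m+3)}{4m^2+14m+9}.
\]
The latter exceeds $8m$ only for $m=1$. For $S^{15}\to S^8$, the two numbers are $24$ and $\frac{352}{19}$. So our argument is special to $\bR^8$.
\end{Remark}

\section{Construction of the shrinker}

Throughout this section, $\ep>0$ and $0<\sigma\le4$ unless stated otherwise. We consider the solution from Lemma \ref{lem local}, continued to its maximal interval. For small $r>0$, it satisfies
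\begin{equation}\label{eq region}
p>0,\qquad y>0,\qquad R>0.
\end{equation}
Let $T=T(\ep,\sigma)\in(0,\infty]$ be the supremum of all $r_0$ such that the solution exists and satisfies \eqref{eq region} on $(0,r_0)$. Our goal is to find parameters with $T=\infty$.

\subsection{The exit time}

\begin{Lemma}\label{lem controlled}
The solution is controlled on $(0,T)$. If $T<\infty$, then it extends beyond $T$, and at least one of $p(T)$, $y(T)$, $R(T)$ is zero.
\end{Lemma}

\begin{proof}
We first show that $f'\ge0$. This is clear if $\sigma=4$. If $\sigma<4$, then $\psi=f'$ is positive for small $r$. Differentiating $f''+\xi f'=4-f$ gives
\[
\psi''+\xi\psi'=\Big(Q-\frac12\Big)\psi.
\]
Suppose that $\psi$ has a first zero $r_1\in(0,T)$, and let $u=r_1-r$. We have $\xi(r_1)=H(r_1)>0$ and $\xi'\le-\frac12$, so $\xi>u/2$ on $(0,r_1)$. On this interval,
\[
\big(\rho(u\psi'+\psi)\big)'=\rho\psi\Big(uQ+\xi-\frac u2\Big)>0.
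\]
But $\rho(u\psi'+\psi)$ vanishes at both ends, a contradiction. Hence $f'\ge0$, and $f\ge\sigma>0$.

Since $f'^2=f-R<f$ and $f(0)\le4$, we have $\sqrt f\le2+r/2$. Wherever $\xi>0$, we have $H\ge\xi$, and hence $\xi'\le-\xi^2/7$. This implies $\xi\le7/r$. For $r\ge4$ we also have $\xi\le\frac74-\frac12(r-4)$. In both ranges, $\xi\le\frac7r+4-\frac r2$.

It follows that $V'/V=\xi+f'\le\frac7r+6$. Since $V/r^7\to1$ at the origin, $V\le r^7e^{6r}$. Finally, $a\le b$ because $w(0)=0$ and $w'=-y<0$. This proves \eqref{eq controlled}. The last assertion follows from Lemma \ref{lem bounds}.
\end{proof}

\begin{Lemma}\label{lem exit}
Suppose that $T=T(\ep,\sigma)<\infty$.
\begin{enumerate}[(a)]
\item If $p(T)=0$, then $\lambda_a(T)\le\frac12$. If $y(T)=0$, then $z(T)<\frac15$.
\item The numbers $p(T)$, $y(T)$, $R(T)$ are not all zero.
\item The exit time is finite near $(\ep,\sigma)$ and continuous at $(\ep,\sigma)$.
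\end{enumerate}
\end{Lemma}

\begin{proof}
(a) If $p(T)=0$, then $0\ge p'(T)=\lambda_a(T)-\frac12$. Next, $z$ decreases strictly from $1$. If $z(T)\ge\frac15$, then $F(z)>0$ on $(0,T)$, and \eqref{eq y} gives $y(T)>0$.

(b) If all three vanish, then (a) gives $\lambda_b<\lambda_a\le\frac12$ at $T$. Since $p(T)=q(T)=0$, \eqref{eq R} gives $R(T)=7-S\ge\frac72$, a contradiction.

(c) We claim that one of $p,y,R$ vanishes at $T$ with negative derivative. If $y(T)=0$, then $y'(T)=F(z)/a^2<0$ by (a). So assume that $y(T)>0$.

Suppose that $p(T)=p'(T)=0$. Then, at $T$,
\[
p''=\lambda_a'=-\frac{16a^2}{b^4}q<0,
\]
which contradicts $p>0$ on $(0,T)$.

Suppose that $R(T)=R'(T)=0$. Then $f'(T)=\sqrt{f(T)}>0$, so $\Ric_a-\Ric_b=f'y>0$ at $T$. By \eqref{eq basic2}, $R''(T)=-2|\Ric|^2<0$, which contradicts $R>0$ on $(0,T)$. The claim is proved.

By the claim and continuous dependence, the exit time is upper semicontinuous. By Lemma \ref{lem local}(a), \eqref{eq region} holds on a fixed interval $(0,r_1]$ for all nearby parameters. Continuous dependence on compact subintervals of $[r_1,T)$ then gives lower semicontinuity.
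\end{proof}

\subsection{Extreme values of the parameters}

\begin{Lemma}\label{lem small eps}
There is an $\ep_0>0$ with the following property. If $\ep\le\ep_0$, $\sigma\in(0,4]$ and $T<\infty$, then $y(T)>0$.
\end{Lemma}

\begin{proof}
Otherwise, by Lemma \ref{lem exit}(a), there are parameters $(\ep_i,\sigma_i)$ with $\ep_i\to0$ and radii $s_i<T_i$ with $z_i(s_i)=\frac15$. Thus
\begin{equation}\label{eq total}
\int_0^{s_i}y_i\,dr=-w_i(s_i)=\frac12\log5>0.8.
\end{equation}
By Lemma \ref{lem local}, $w_i$ and $y_i$ tend to zero uniformly on a fixed interval $[0,r_1]$. On $[r_1,\min\{s_i,20\}]$, we have
\[
w_i'=-y_i,\qquad y_i'=-\xi_iy_i+\frac{F(z_i)}{a_i^2},\qquad |F(z_i)|\le16|w_i|,
\]
and $\xi_i$ and $a_i^{-1}$ are uniformly bounded by Lemma \ref{lem bounds}. Gronwall's inequality gives $w_i(\min\{s_i,20\})\to0$. In particular, $s_i>20$ for large $i$.

On $[20,s_i]$ we have $\xi_i\le-5$ and $F(z_i)\ge0$, so $y_i'\ge5y_i$. By \eqref{eq bounds1},
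\[
\int_{20}^{s_i}y_i\,dr\le\frac{y_i(s_i)}5\le\frac1{20}\Big(\frac7{20}+6\Big)<0.4.
\]
This contradicts \eqref{eq total} for large $i$.
\end{proof}

\begin{Lemma}\label{lem large eps}
There is an $\ep_1>\ep_0$ with the following property. If $\ep\ge\ep_1$, $\sigma\in(0,4]$ and $T<\infty$, then $p(T)$ and $R(T)$ are not both zero.
\end{Lemma}

\begin{proof}
Suppose that $\ep_i\to\infty$, $T_i<\infty$ and $p_i(T_i)=R_i(T_i)=0$. By Lemma \ref{lem exit}(a), $\lambda_a\le\frac12$ at $T_i$, so $a_i(T_i)\ge2$. Since $a^7\le V\le r^7e^{6r}$, the $T_i$ are bounded away from zero.

After passing to a subsequence, $T_i\to T_\infty\in(0,\infty]$. By Lemma \ref{lem bounds}, we may also assume that the solutions converge locally uniformly to a controlled solution on $(0,T_\infty)$. If $T_\infty<\infty$, then the points reached at $T_i$ lie in a compact subset of $\mathcal P$, so the convergence extends to a neighborhood of $T_\infty$.

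Fix a small $\kappa>0$ and let $r_i=\sqrt{\kappa/\ep_i}\to0$. By Lemma \ref{lem local}(b), $w_i(r_i)\le-\kappa/2$ for large $i$. Since $w_i$ is decreasing, the limit has $z_0\le e^{-\kappa}<1$. Proposition \ref{prop rigid} shows that the limit has $z\equiv\frac15$.

If $T_\infty<\infty$, then at $T_\infty$ the limit satisfies $p=q=R=0$ and $\lambda_b=\lambda_a\le\frac12$. This is impossible, because \eqref{eq R} gives $R=7-S\ge\frac72$ there.

So $T_\infty=\infty$, and the limit is the Jensen cone by Proposition \ref{prop rigid}. Since $y_i>0$ on $(0,T_i)$, this contradicts Lemma \ref{lem osc}.
\end{proof}

\begin{Lemma}\label{lem small sigma}
There is a $\sigma_0\in(0,1)$ such that, for $\sigma=\sigma_0$ and all $\ep\in[\ep_0,\ep_1]$, we have $T<\infty$, $R(T)=0$, $p(T)>0$ and $y(T)>0$.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem local}(a), there is an $r_1>0$ such that $p$, $y$ and $f'$ are positive on $(0,r_1]$ for all $(\ep,\sigma)\in[\ep_0,\ep_1]\times[0,1]$. It suffices to show that $T<r_1$ for all small $\sigma>0$, uniformly in $\ep$.

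If not, a limit of solutions gives a solution with $\sigma=0$ and $\ep\in[\ep_0,\ep_1]$ such that $R\ge0$ on the ball $\{r\le r_1\}$. We have $R(0)=0$ and $\Delta_fR\le R$, so $R\equiv0$ on this ball by the strong maximum principle. Then $\Ric\equiv0$ by \eqref{eq basic2}. This contradicts $\Ric_a-\Ric_b=f'y>0$.
\end{proof}

\subsection{Existence of a complete solution}

\begin{Proposition}\label{prop exist}
There is a point $(\ep,\sigma)\in D:=[\ep_0,\ep_1]\times[\sigma_0,4]$ with $T(\ep,\sigma)=\infty$.
\end{Proposition}

\begin{proof}
Suppose that $T<\infty$ on $D$. By Lemmas \ref{lem controlled} and \ref{lem exit}(c), $p(T)$, $y(T)$ and $R(T)$ are continuous nonnegative functions on $D$, and their minimum is identically zero. Define
\[
G_1=R(T)-\min\{p(T),y(T)\}.
\]
On the side $\{\sigma=\sigma_0\}$, $G_1<0$ by Lemma \ref{lem small sigma}. On the side $\{\sigma=4\}$, we have $R\equiv4$, so $G_1=4$. The zero set of $G_1$ is the union of the closed sets
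\[
A=\{R(T)=p(T)=0\},\qquad B=\{R(T)=y(T)=0\}.
\]

These sets are disjoint by Lemma \ref{lem exit}(b). By Lemma \ref{lem small eps}, $B$ does not meet the side $\{\ep=\ep_0\}$. By Lemma \ref{lem large eps}, $A$ does not meet the side $\{\ep=\ep_1\}$. Hence there is a continuous function $G_2$ on $D$ with
\[
G_2=-1\ \text{ on }A\cup\{\ep=\ep_0\},\qquad G_2=1\ \text{ on }B\cup\{\ep=\ep_1\}.
\]
By the Poincar\'e-Miranda theorem, $G_1$ and $G_2$ have a common zero. This is absurd, since $G_2=\pm1$ on the zero set of $G_1$.
\end{proof}

\section{Geometry of the shrinker and applications}

\subsection{Behavior at infinity}

\begin{proof}[Proof of Theorem \ref{thm main}]
Take the solution from Proposition \ref{prop exist}. By Lemma \ref{lem local}, it defines a smooth solution of \eqref{eq shrinker} on $\bR^8$. The metric is complete, since $r=d_g(0,\cdot)$ is proper. It has $R>0$ everywhere. Away from the origin,
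\[
\nabla^2r^2=2dr^2+2r\big(pa^2g_{\mathcal V}+qb^2g_{\mathcal H}\big)>0,
\]
and $\nabla^2r^2=2g$ at the origin. This proves (b).

We turn to the asymptotics. By \eqref{eq bounds1}, $\rho'/\rho=-r/2+O(1)$ as $r\to\infty$. Therefore
\begin{equation}\label{eq tail}
\frac1{\rho(r)}\int_r^\infty\rho=\frac2r+O(r^{-2}).
\end{equation}
Since $p$ and $q$ are bounded at infinity, $\rho p$ and $\rho q$ tend to zero. So \eqref{eq ODE} gives
\begin{equation}\label{eq pq}
p(r)=\frac1{\rho(r)}\int_r^\infty\rho\Big(\frac12-\lambda_a\Big),\qquad
q(r)=\frac1{\rho(r)}\int_r^\infty\rho\Big(\frac12-\lambda_b\Big).
\end{equation}
Moreover,
\[
\lambda_a'=-\frac{4p}{a^2}+\frac{8a^2}{b^4}(p-2q)<0.
\]
As $p>0$, \eqref{eq pq} shows that $\lambda_a<\frac12$ somewhere. Hence $\frac12-\lambda_a$ is bounded below by a positive constant for large $r$. By \eqref{eq tail} and \eqref{eq pq}, $p\ge c/r$ for large $r$, where $c\in(0,\frac12)$ is a constant.

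It follows that $0<\lambda_a,\lambda_b\le12a^{-2}=O(r^{-2c})$. Substituting this back into \eqref{eq pq}, we get
\[
p=\frac1r+O(r^{-1-2c}),\qquad q=\frac1r+O(r^{-1-2c}).
\]
Thus $a/r\to\alpha$ and $b/r\to\beta$ for some $0<\alpha<\beta$. The functions $a/r$ and $b/r$ are then bounded above and below by positive constants on $(0,\infty)$. This proves (a).

Since $f'=r/2+O(1)$, \eqref{eq Ric} gives $\Ric_a\to0$ and $\Ric_b\to0$. Also, $H'=-\xi H+S-\frac72\to0$, so $\Ric_r\to0$. Munteanu and Wang \cite{MW17} proved that a shrinker whose Ricci curvature tends to zero at infinity is asymptotically conical. In our case, the cone is $dr^2+r^2(\alpha^2g_{\mathcal V}+\beta^2g_{\mathcal H})$, and $\AVR=\alpha^3\beta^4$. This proves (c).

Suppose that $g$ is a nontrivial Riemannian product. Both factors are contractible, hence noncompact. Since the curvature of $g$ tends to zero at infinity, both factors are flat, which contradicts $R>0$. So $g$ is irreducible.

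An irreducible metric that is not Ricci-flat has at most one parallel complex structure, up to sign. Such a structure would be invariant under the connected group $\Sp(2)\Sp(1)$. But no complex structure on $T_0\bR^8$ commutes with this group. This proves (d).
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{cor app}]
(a) Take the product of the shrinker in Theorem \ref{thm main} with the Gaussian soliton on $\bR^{n-8}$. It is nonflat and bi-Lipschitz to $\bR^n$. The squared distance from the origin is strictly convex, so it is strictly subharmonic on every minimal submanifold of positive dimension. By the maximum principle, such a submanifold cannot be closed.

(b) Stolarski \cite{Sto22} proved that, for every asymptotically conical shrinker, there is a Ricci flow on a closed manifold which forms a finite-time singularity modeled on it. Apply this to the shrinker in Theorem \ref{thm main}.
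\end{proof}

\begin{thebibliography}{BCCD24}

\bibitem[AK22]{AK22} Angenent, Sigurd; Knopf, Dan. \emph{Ricci solitons, conical singularities, and nonuniqueness}. Geom. Funct. Anal. 32 (2022).

\bibitem[Arn88]{Arn88} Arnold, Vladimir I. \emph{Geometrical methods in the theory of ordinary differential equations}. Second edition, Springer, 1988.

\bibitem[BCCD24]{BCCD24} Bamler, Richard H.; Cifarelli, Charles; Conlon, Ronan J.; Deruelle, Alix. \emph{A new complete two-dimensional shrinking gradient K\"ahler-Ricci soliton}. Geom. Funct. Anal. 34 (2024).

\bibitem[Bes87]{Bes87} Besse, Arthur L. \emph{Einstein manifolds}. Springer, 1987.

\bibitem[BiW15]{BiW15} Bizo\'n, Piotr; Wasserman, Arthur. \emph{Nonexistence of shrinkers for the harmonic map flow in higher dimensions}. Int. Math. Res. Not. (2015).

\bibitem[Bre16]{Bre16} Brendle, Simon. \emph{Embedded self-similar shrinkers of genus $0$}. Ann. of Math. 183 (2016).

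\bibitem[BuW26]{BuW26} Buttsworth, Timothy; Wood, Henry. \emph{A compact non-K\"ahler shrinking Ricci soliton}. arXiv:2611.20552 (2026).

\bibitem[Buz11]{Buz11} Buzano, Maria. \emph{Initial value problem for cohomogeneity one gradient Ricci solitons}. J. Geom. Phys. 61 (2011).

\bibitem[CCZ08]{CCZ08} Cao, Huai-Dong; Chen, Bing-Long; Zhu, Xi-Ping. \emph{Recent developments on Hamilton's Ricci flow}. Surv. Differ. Geom. 12 (2008).

\bibitem[CZ26]{CZ26} Chan, Pak-Yeung; Zhang, Yongjia. \emph{Rigidity and gap theorems for Ricci shrinkers}. arXiv:2605.08884 (2026).

\bibitem[Chi24]{Chi24} Chi, Hanci. \emph{Non-shrinking Ricci solitons of cohomogeneity one from the quaternionic Hopf fibration}. Preprint (2024).

\bibitem[CDS24]{CDS24} Conlon, Ronan J.; Deruelle, Alix; Sun, Song. \emph{Classification results for expanding and shrinking gradient K\"ahler-Ricci solitons}. Geom. Topol. 28 (2024).

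\bibitem[DHW13]{DHW13} Dancer, Andrew S.; Hall, Stuart J.; Wang, McKenzie Y. \emph{Cohomogeneity one shrinking Ricci solitons: an analytic and numerical study}. Asian J. Math. 17 (2013).

\bibitem[DW11]{DW11} Dancer, Andrew S.; Wang, McKenzie Y. \emph{On Ricci solitons of cohomogeneity one}. Ann. Global Anal. Geom. 39 (2011).

\bibitem[DiG21]{DiG21} Di Giovanni, Francesco. \emph{Rotationally symmetric Ricci flow on $\bR^{n+1}$}. Adv. Math. 381 (2021).

\bibitem[FIK03]{FIK03} Feldman, Mikhail; Ilmanen, Tom; Knopf, Dan. \emph{Rotationally symmetric shrinking and expanding gradient K\"ahler-Ricci solitons}. J. Differential Geom. 65 (2003).

\bibitem[Jen73]{Jen73} Jensen, Gary R. \emph{Einstein metrics on principal fibre bundles}. J. Differential Geom. 8 (1973).

\bibitem[Kot08]{Kot08} Kotschwar, Brett. \emph{On rotationally invariant shrinking Ricci solitons}. Pacific J. Math. 236 (2008).

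\bibitem[Lep90]{Lep90} Lepin, L. A. \emph{Self-similar solutions of a semilinear heat equation}. Mat. Model. 2 (1990).

\bibitem[MW17]{MW17} Munteanu, Ovidiu; Wang, Jiaping. \emph{Conical structure for shrinking Ricci solitons}. J. Eur. Math. Soc. 19 (2017).

\bibitem[OW07]{OW07} Oliynyk, Todd A.; Woolgar, Eric. \emph{Rotationally symmetric Ricci flow on asymptotically flat manifolds}. Comm. Anal. Geom. 15 (2007).

\bibitem[Sto22]{Sto22} Stolarski, Maxwell. \emph{Closed Ricci flows with singularities modeled on asymptotically conical shrinkers}. arXiv:2202.03386 (2022).

\bibitem[WW25]{WW25} Wang, Jie; Wang, Youde. \emph{Rigidity and $\ep$-regularity theorems of Ricci shrinkers}. Calc. Var. Partial Differential Equations 64 (2025), Paper No. 42.

\bibitem[WZ26]{WZ26} Wang, Ganqi; Zhang, Yongjia. \emph{A gap theorem for metric solitons and its applications}. arXiv:2608.19565 (2026).

\bibitem[Yo12]{Yo12} Yokota, Takumi. \emph{Addendum to `Perelman's reduced volume and a gap theorem for the Ricci flow'}. Comm. Anal. Geom. 20 (2012).

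\end{thebibliography}

\end{document}
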